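# The Beurling estimate for the p-Laplacian and the structure of optimal Dirichlet networks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a planar $p$-harmonic function vanishing on an arbitrary continuum decays at least like $\operatorname{dist}^{1-1/p}$. The exponent is sharp, and the estimate improves at every scale where the continuum is not close to a half-line. We deduce the structure of the connected sets of prescribed length that maximize the first Dirichlet eigenvalue of the $p$-Laplacian. For every $1<p<\infty$ and every length, in a convex or $C^{1,1}$ domain, each maximizer is a finite tree of regular arcs meeting in threes at $120^\circ$. The same holds for the penalized $p$-compliance problem.

## 1. Introduction

Let $1<p<\infty$ and let $\Omega\subset\mathbb R^2$ be a bounded Lipschitz domain. Write $\lambda_p(D)$ for the first Dirichlet eigenvalue of the $p$-Laplacian on $D$. Tilli and Zucco [TZ] introduced the problem

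$$\max\{\lambda(\Sigma):=\lambda_p(\Omega\setminus\Sigma)\ :\ \Sigma\subset\overline\Omega\text{ a continuum},\ \mathcal H^1(\Sigma)\le L\}.\tag{E}$$

They proved existence, found the limiting density of maximizers as $L\to\infty$, and left regularity open. A companion problem, going back in constrained form to [BS], is to minimize over continua $\Sigma\subset\overline\Omega$ the penalized compliance

$$\max_{u\in W_0^{1,p}(\Omega\setminus\Sigma)}\int\Big(fu-\frac1p|\nabla u|^p\Big)+\Lambda_0\,\mathcal H^1(\Sigma),\qquad \Lambda_0>0.\tag{C}$$

### Previous results

For (C) with $p=2$, Chambolle, Lamboley, Lemenant and Stepanov [CLLS] proved that minimizers are finite trees of regular arcs. They use Bonnet's monotonicity formula [Bo], whose analogue for linear elasticity was recently found in [LLN].

For (C) with $p\ne2$, Bulanyi and Lemenant [BL] proved absence of loops, Ahlfors regularity, and $C^{1,a}$ regularity at almost every point (see [Bu] for higher dimensions). They state that they expect a finite union of curves, and identify the lack of a sharp monotonicity formula as the obstacle.

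For (E), I know of no regularity result beyond the Ahlfors regularity mentioned in [TZ], even for $p=2$.

The missing analytic fact is a nonlinear version of Beurling's $\operatorname{dist}^{1/2}$ estimate for harmonic functions. Sharp exponents for $p$-harmonic functions are known in sectors, including $1-1/p$ for a straight slit [Ar, LS]. For arbitrary continua, Wiener-type estimates give some positive exponent [HKM], and radial barriers give $1-1/(p-1)$ when $p>2$.

### New results

Put $m=p-1$, $\beta=m/p$ and $p'=p/m$. The torsion function $\tau_D\in W_0^{1,p}(D)$ solves $-\Delta_p\tau_D=1$.

Let $K$ be closed and $0<\varepsilon\le1/10$. A dyadic number $\rho=2^{-i}\le1$ is **$\varepsilon$-wide** for $K$ at $x$ if there are $y,y'\in K$ with

$$\varepsilon\rho<|y-x|,\,|y'-x|<\rho/\varepsilon,\qquad \angle(y-x,\,y'-x)>\varepsilon .$$

Let $N_\varepsilon(K,x,r)$ be the number of $\varepsilon$-wide scales $\rho\ge r$.

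**Theorem A.** Let $D\subset B_R$ be open, and suppose every component of $K=\mathbb R^2\setminus D$ has diameter at least $1/R$. Put $d(x)=\operatorname{dist}(x,K)$. Then

$$\tau_D(x)\le C\,d(x)^{1-1/p}\exp\big(-c\,N_\varepsilon(K,x,d(x))\big)\qquad(x\in D),$$

where $C,c>0$ depend only on $p,R,\varepsilon$.

**Corollary (Beurling estimate).** Let $K$ be a continuum joining $0$ to $\partial B_1$. Let $u\le1$ be $p$-subharmonic in $B_1\setminus K$, with $\limsup u\le0$ on $K\cap B_1$. Then $u(x)\le C_p|x|^{1-1/p}$.

Indeed, take a subcontinuum $K'\subset\overline B_{1/2}$ joining $0$ to $\partial B_{1/2}$, and compare $u$ with a multiple of $\tau_{B_2\setminus K'}$. The straight slit shows that the exponent is sharp.

**Theorem B.** Let $\Sigma$ be any solution of (E), for any $L>0$, or any solution of (C) with $f\in L^\infty$ that has more than one point. Put $\Omega^*=\overline\Omega$ if $\Omega$ is convex or $C^{1,1}$, and $\Omega^*=\Omega$ otherwise.

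Then $\Sigma$ contains no closed loop. Moreover there is $a\in(0,1)$ such that, near each $x\in\Sigma\cap\Omega^*$, the set $\Sigma$ is one of the following:

1. a $C^{1,a}$ arc through $x$;
2. three arcs, $C^{1,a}$ up to $x$, meeting at $120^\circ$;
3. a single arc ending at $x\in\Omega$, locally $C^{1,a}$ away from $x$.

In particular, $\Sigma$ is a finite tree if $\Omega$ is convex or $C^{1,1}$.

As in [CLLS], the existence of a tangent at an endpoint is not claimed. The case $p=1$ and the variable coefficients allowed in [TZ] are not treated.

Sections 2 and 3 prove Theorem A by an explicit calibration. Section 4 derives Theorem B from an inequality (P). Sections 5 and 6 prove (P). For (E) this requires handling a multiple eigenvalue and a possibly vanishing Lagrange multiplier.

### Conventions

We identify $\mathbb R^2$ with $\mathbb C$, and write $A(\xi)=|\xi|^{p-2}\xi$ and $*W=-W_2\,dx+W_1\,dy$.

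We use freely the comparison principle, Hopf's barrier, Harnack's inequality, interior $C^{1,\alpha}$ estimates [HKM, To], and simplicity of $\lambda_p$ on connected open sets [Li]. In particular, torsion functions and first eigenfunctions satisfy Harnack's inequality on $B_{d(x)/2}(x)$, and $|\nabla u|\le Cu/d$. For torsion functions the source term is absorbed using $\tau_D\ge cd^{p'}$.

The definition of wide scales gives the following stability property.

**(W)** Suppose we change $K$ inside $B_{10r}(x)$, move $x$ by at most $10r$, and replace $r$ by some $r'\le10r$. Then the new $N_{\varepsilon/2}$ is at least the old $N_\varepsilon$ minus $C_\varepsilon$. The same holds if we apply a diffeomorphism $\Psi$ with $\|D\Psi-I\|_\infty\le\varepsilon/10$.

## 2. A calibration

Write $\mathsf c=\cos\theta$, $\mathsf s=\sin\theta$ and $\varrho=|m\mathsf c+i\mathsf s|$. On

$$\mathcal M=\{(z,u,v):z\in\mathbb C\setminus\{0\},\ u\ge0,\ (u,v)\ne(0,0)\}$$

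introduce coordinates $j,l\in\mathbb R$, $\theta\in[-\pi/2,\pi/2]$, $\alpha\in\mathbb R/2\pi\mathbb Z$ by

$$u=e^{j-ml}\mathsf c,\qquad v=e^{j-l}\mathsf s,\qquad z=\tfrac1p\,e^{j-pl}e^{i(\theta+\alpha)}(m\mathsf c+i\mathsf s).\tag{1}$$

This is a bijection. The quantity

$$vu^{-m}|z|^{m-1}=p^{1-m}\tan\theta\,(m^2+\tan^2\theta)^{(m-1)/2}$$

increases strictly from $-\infty$ to $\infty$, so it determines $\theta$. Then $j,l,\alpha$ are determined. Formula (4) below shows that the differential is invertible.

Write $z=e^{t+i\varphi}$ and $d\mu=dt\wedge d\varphi=|z|^{-2}dx\wedge dy$. Then

$$t=j-pl+\log(\varrho/p),\qquad \varphi=\alpha+\sigma(\theta),\qquad \sigma(\theta):=\theta+\arg(m\mathsf c+i\mathsf s),$$

$$u|z|^{-\beta}\asymp e^{j/p}\mathsf c,\qquad |v||z|^{-1/p}\asymp e^{\beta j}|\mathsf s|.\tag{2}$$

Define

$$g(\theta)=-\log\varrho-\frac{p(m-1)}{2m}\mathsf c^2,\qquad h(\theta)=\frac pm\int_0^\theta(\cos^2+m\sin^2),\qquad \kappa=\frac{p^2}{4m}\ge1,$$

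$$\Xi=g\,d\varphi+\sigma\,dt-h\,dj,\qquad \Theta=d\mu+d\Xi,\qquad \Lambda=\kappa j-t .$$

At $\theta=\pm\pi/2$ we have $g=0$, $\sigma=\pm\pi$ and $h=\pm\pi\kappa$. Hence

$$\Xi=-\pi\operatorname{sign}(v)\,d\Lambda\quad\text{and}\quad e^{i\alpha}=-e^{i\varphi}\qquad\text{on }\{u=0\}.\tag{3}$$

**Lemma 1.** Consider a graph $z\mapsto(z,u(z),v(z))$ in $\mathcal M$, and write $dv=*W$. Put

$$\xi=e^{-l-i(\theta+\alpha)}\nabla u,\qquad \zeta=e^{-ml-i(\theta+\alpha)}W,$$

$$\gamma=\zeta-A(\xi),\qquad G=(1+|\xi|)^{p-2}|\xi-1|^2,\qquad n=\max(p,p').$$

Then, on the graph and with constants depending only on $p$,

$$\Theta\ge\big(cG-C|\gamma|-C|\gamma|^{p'}\big)\,d\mu,$$

$$|z|\big(|\nabla j|+|\nabla\alpha|\big)\le C\big(G^{1/2}+G^{1-1/n}+|\gamma|\big).$$

*Proof.* Translations of $j,l,\alpha$ act by dilations and rotations that preserve $\Theta,\mu,\xi,\zeta$. So we may work at a point with $j=l=\theta+\alpha=0$. Put $a=dj/p$, $b=d\alpha/p$ and $e=a-dl$. Differentiating (1) gives

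$$\begin{aligned}dx&=m\mathsf c\,e-\mathsf s(b+d\theta),&\qquad \omega_1:=du-dx&=\mathsf c\,a+\mathsf s\,b,\\ dy&=\mathsf s\,e+\mathsf c(mb+d\theta),&\omega_2:=dv-dy&=m(\mathsf s\,a-\mathsf c\,b).\end{aligned}\tag{4}$$

On the graph, $\omega_1=X_1dx+X_2dy$ and $\omega_2=*Y$, where $X=\xi-1$ and $Y=\zeta-1$. So $|dj|+|d\alpha|\le C(|X|+|Y|)$, which gives the second estimate.

Since $\Theta=d(t+g)\wedge d\alpha+dj\wedge dh$, we have

$$\frac m{p^2}\Theta=m\,e\wedge b+(m-1)\mathsf{sc}\,d\theta\wedge b-(\mathsf c^2+m\mathsf s^2)\,d\theta\wedge a .$$

Put $E=m\mathsf c^2+\mathsf s^2$, $E'=m\mathsf c^2-\mathsf s^2$, $\mathsf d=\mathsf c^2-\mathsf s^2$ and $\nu=(m-1)^2/m$. Let

$$I_1=dx\wedge\omega_2+m\,dy\wedge\omega_1,\qquad I_2=dy\wedge\omega_2-dx\wedge\omega_1 .$$

By (4), $\omega_1\wedge\omega_2=-m\,a\wedge b$, and $I_1,I_2$ have the following coefficients.

| | $e\wedge a$ | $e\wedge b$ | $d\theta\wedge a$ | $d\theta\wedge b$ | $a\wedge b$ |
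|---|---|---|---|---|---|
| $I_1$ | $mp\,\mathsf{sc}$ | $-mE'$ | $m\mathsf d$ | $2m\,\mathsf{sc}$ | $-mE'$ |
| $I_2$ | $-m\mathsf d$ | $-2m\,\mathsf{sc}$ | $p\,\mathsf{sc}$ | $-E'$ | $-(m^2+1)\mathsf{sc}$ |

The identities

$$\mathsf dE'+2p\,\mathsf s^2\mathsf c^2=E,\qquad m\mathsf d^2+p^2\mathsf s^2\mathsf c^2=E(\mathsf c^2+m\mathsf s^2),\qquad pE'-2m\mathsf d=(m-1)E$$

now give

$$\frac{mE}{p^2}\Theta=(E+p\nu\,\mathsf s^2\mathsf c^2)\,\omega_1\wedge\omega_2-\mathsf d\,I_1-p\,\mathsf{sc}\,I_2 .$$

On the graph the right side equals $F\,dx\wedge dy$, where

$$F=(E+p\nu\,\mathsf s^2\mathsf c^2)\,X\cdot Y-\mathsf d\,(Y_1-mX_1)-p\,\mathsf{sc}\,(Y_2-X_2).$$

Suppose first that $\zeta=A(\xi)$. Put

$$P=m|\xi|^p-p\zeta_1+1,\qquad Q=|\xi|^p-p\xi_1+m .$$

By Young's inequality, $P$ and $Q$ are nonnegative and vanish only at $\xi=1$. They have nondegenerate Hessians there and grow like $|\xi|^p$. So both are comparable to $G$.

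Since $P=mX\cdot Y-(Y_1-mX_1)$ and $Q=X\cdot Y+(Y_1-mX_1)$,

$$F=\mathsf c^2(1+\nu\mathsf s^2)P+\mathsf s^2(1+\nu\mathsf c^2)Q-p\,\mathsf{sc}\,(\zeta_2-\xi_2).\tag{5}$$

We claim that

$$p^2(\zeta_2-\xi_2)^2\le4\nu PQ.\tag{6}$$

Write $\xi=qe^{i\psi}$ with $q=e^{2y}$. Then $P=P_0+pq^m(1-\cos\psi)$ and $Q=Q_0+pq(1-\cos\psi)$, where $P_0,Q_0\ge0$ are the values at $\psi=0$. Therefore

$$PQ\ge\frac p2\sin^2\psi\,(qP_0+q^mQ_0)=2p\,q^p\sin^2\psi\,\big(m\sinh^2y+\sinh^2my\big),$$

while $(\zeta_2-\xi_2)^2=4q^p\sin^2\psi\,\sinh^2((m-1)y)$.

Now use $|\sinh ky|\le k|\sinh y|$ for $0\le k\le1$. It bounds $p\sinh^2((m-1)y)$ by $2\nu\sinh^2my$ if $m\ge1$, and by $2\nu m\sinh^2y$ if $m\le1$. This proves (6).

The first two terms of (5) sum to at least $2|\mathsf{sc}|\sqrt{(1+\nu)PQ}$. By (6),

$$F\ge\Big(1-\sqrt{\nu/(1+\nu)}\Big)(\mathsf c^2P+\mathsf s^2Q)\ge cG .$$

For general $\zeta$, the value of $F$ changes by at most $C|\gamma|(1+|\xi|)\le C|\gamma|(1+G^{1/p})$. Young's inequality finishes the proof. ∎

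On the surface $j=\alpha=0$, (4) gives $\xi=\zeta=1$. Since $\sigma'>0$, this surface is the graph of a $p$-harmonic function $U_0$ on $\mathbb C\setminus(-\infty,0]$ and of its conjugate. This is the classical slit solution, and

$$U_0\asymp|z|^\beta(\pi-|\varphi|),\qquad|\nabla U_0|\asymp|z|^{-1/p}.$$

When $p=2$ and $u+iv$ is holomorphic, $\Theta$ is the area form pulled back by $\log((u+iv)^2/z)$. The next section is thus a nonlinear version of Ahlfors' length–area method.

## 3. Proof of Theorem A

After a dyadic dilation, the components of $K$ have diameter at least $4$. Exhaust $D$ by smooth open sets, filling in any holes contained in $D$. Their torsion functions converge to $\tau_D$. Enlarging $K$ decreases $d$ and increases $N_\varepsilon$, so we may assume that $D$ is smooth. Then $k^*=\max\tau_D/d^\beta$ is finite and attained.

Since $\tau_D\le C$, only points with $d\le1/100$ need attention. Fix such a point $x_0$, and put $d=d(x_0)$ and $k=\tau_D(x_0)/d^\beta$. Constants $C,c$ are independent of $D$ and $x_0$. Constants $M$ may depend on them.

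### Step 1: adding a slit

Let $\ell=d\,(k/2k^*)^{1/\beta}\le d/2$. Attach to $K$ a segment of length $\ell$ that starts at a point of $K$ nearest to $x_0$ and points towards $x_0$. Choose coordinates so that this slit is $[-\ell,0]$. Let $\tilde\tau$ be the torsion function of $\tilde D=D\setminus[-\ell,0]$.

On the slit, $\tau_D\le k^*\ell^\beta=\tau_D(x_0)/2$. By comparison, $\tilde\tau\ge\tau_D-\tau_D(x_0)/2$, so $\tilde\tau(x_0)\ge kd^\beta/2$.

Apply a Harnack chain of length $O(\log(d/\ell))$ in $B_d(x_0)\setminus[-\ell,0]$, and Hopf's barrier on both sides of the slit. On $|z|=\ell/2$ this gives

$$\tilde\tau\ge k_1U_0,\qquad k_1:=c\,k\,(k/k^*)^{C}.\tag{7}$$

By comparison, (7) holds throughout $B_{\ell/2}$.

Barriers also show that $\tilde\tau$ is Lipschitz away from $0$. Near $0$ we have $-\Delta_p(U_0-U_0^2)\ge c$. Hence $\tilde\tau\le MU_0$ there, and so $|\nabla\tilde\tau|\le M|z|^{-1/p}$.

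### Step 2: the graph

Choose $r_0\in(1/2,1)$ with $\partial B_{r_0}$ transversal to $\partial D$. Let $D_0$ be the component of $\tilde D\cap B_{r_0}$ adjacent to $0$. It is simply connected because the components of $K$ are large. Its boundary is one piecewise smooth closed path. With positive orientation, this path leaves $0$ along the lower side of the slit and returns along the upper side.

Let $\eta$ be a Lipschitz cutoff, equal to $1$ on $B_{1/4}$, positive in $B_{r_0}$, and zero on $\partial B_{r_0}$. On $D_0$ define

$$u=\eta\tilde\tau,\qquad dv=*\big(A(\nabla\tilde\tau)+z/2\big).$$

The last form is closed. Since $|\nabla v|\le M|z|^{-\beta}$, we can normalize $v$ so that $v\to0$ at $0$.

By (7), near $0$ we have $v\ge|z|^{1/p}/M$ on the upper side of the slit and $v\le-|z|^{1/p}/M$ on the lower side. By the gradient bound, these inequalities persist, with a larger $M$, in narrow sectors next to the slit. Outside those sectors, $u\ge|z|^\beta/M$. By (2), $j$ is bounded below near $0$, so

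$$\Lambda\to+\infty\quad\text{as }z\to0 .$$

Also by (2), $\Lambda\to-\infty$ at every other common zero of $u$ and $v$.

Where $\Lambda\ge0$ we have $j\ge t/\kappa\ge t$, because $t\le0$. Hence $l\ge-C$ there. It follows that on $\{\Lambda\ge0\}$ we have $|\gamma|\le C|z|$ in $B_{1/4}$, and $|\gamma|\le C(1+|\nabla\tilde\tau|^m)$ elsewhere. Consequently

$$\int_{\{\Lambda\ge0\}}\big(|\gamma|+|\gamma|^{p'}\big)\,d\mu\le C.\tag{8}$$

### Step 3: integration

For small $\delta$ and large $T$, let

$$\chi_T(s)=\big(1-e^{-\delta\min(s,T-s)}\big)^n\quad\text{on }[0,T],\qquad\chi_T=0\text{ elsewhere}.$$

Then $\int\chi_T\ge T-C_\delta$ and $|\chi_T'|\le n\delta\,\chi_T^{1-1/n}(1-\chi_T)$.

Put $\chi=\chi_T(\Lambda)$ on $D_0$ and $\chi=0$ elsewhere, and set

$$\mathcal E=1-\chi+\chi G\ge0 .$$

By Lemma 1,

$$|z||\nabla\chi|\le C\delta\,(\mathcal E+|\gamma|)\qquad\text{a.e. on }\{\chi>0\}.\tag{9}$$

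By Step 2, the support of $\chi$ avoids the singularities of the coordinates (1), so Stokes' theorem applies to $\chi\Xi$. By (3), along $\partial D_0$ this form is the differential of $-\pi\operatorname{sign}(v)\int_{-\infty}^\Lambda\chi_T$. That function is continuous along the boundary path, since it vanishes near the zeros of $v$ other than $0$. Evaluating it at the two ends gives $\int_{\partial D_0}\chi\Xi=-2\pi\int\chi_T$. Thus

$$\int_{D_0}\chi\Theta=\int\chi\,d\mu-2\pi\int\chi_T-\int_{D_0}d\chi\wedge\Xi .\tag{10}$$

Since $d\chi\wedge d\Lambda=0$,

$$d\chi\wedge\Xi=d\chi\wedge\big(g\,d\varphi+(\sigma-h/\kappa)\,dt\big).$$

This is bounded by $C|z||\nabla\chi|\,d\mu$.

By (2) and (7), $j\ge p\log(ck_1(\pi-|\varphi|))$ in $B_{\ell/2}$. So for large $T$ the function $\chi$ vanishes outside

$$S=\big\{-T+p\kappa\log\big(ck_1(\pi-|\varphi|)\big)<t<0\big\}.$$

The set $S$ contains $\{\ell/2<|z|<1\}$, and $\mu(S)\le2\pi T-2\pi p\kappa\log k_1+C$.

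Write $\int\chi\,d\mu=\mu(S)-\int_S(1-\chi)\,d\mu$, and insert Lemma 1, (8) and (9) into (10). The terms $2\pi T$ cancel, leaving

$$c\int_S\mathcal E\,d\mu\le C_\delta-2\pi p\kappa\log k_1+C\delta\int_S\mathcal E\,d\mu .$$

Fixing $\delta$ small, we obtain

$$0\le\int_S\mathcal E\,d\mu\le C-C_1\log k_1,\qquad C_1>0.\tag{11}$$

Apply this at a point where $k=k^*$. It gives $k^*\le C$; if that point has $d>1/100$, the bound is trivial. Returning to an arbitrary $x_0$, (7) and (11) give

$$\int_S\mathcal E\,d\mu\le C-C_2\log k,\qquad C_2>0.\tag{12}$$

### Step 4: wide scales

Put $Z=\chi(e^{i\alpha}+e^{i\varphi})-e^{i\varphi}$. By (3), $Z$ is locally Lipschitz in $B_{1/4}\setminus\{0\}$, also across $\partial D_0$, and $Z=-z/|z|$ on $K$. By Lemma 1 and (9),

$$|z||\nabla Z|\le C\big(\mathcal E+\mathcal E^{1/2}+|z|\big).$$

Let $\rho$ be $\varepsilon$-wide at $0$, with witnesses $y,y'$. Suppose that the annulus $\mathcal A_\rho=\{\varepsilon\rho/2<|z|<2\rho/\varepsilon\}$ lies in $\{\ell<|z|<1/4\}$.

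Every circle of radius at most $\varepsilon^2\rho/100$ about $y$ meets $K$. Integrate along these circles. The mean of $Z$ on $B_{\varepsilon^2\rho/100}(y)$ then differs from $-y/|y|$ by at most

$$\varepsilon/20+C_\varepsilon\rho^{-1}\int_{\mathcal A_\rho}|\nabla Z| .$$

The same holds for $y'$. By Poincaré's inequality, the two means differ by at most $C_\varepsilon\rho^{-1}\int_{\mathcal A_\rho}|\nabla Z|$. Since the angle between $y$ and $y'$ exceeds $\varepsilon$, we get $\rho^{-1}\int_{\mathcal A_\rho}|\nabla Z|\ge c_\varepsilon$. Hence

$$\int_{\mathcal A_\rho}(\mathcal E+|z|)\,d\mu\ge c_\varepsilon .$$

The annuli have bounded overlap. Summing and using (12) gives $k\le C_\varepsilon\exp(-c_\varepsilon N_\varepsilon(K,0,d))$. Since $|x_0|\le d$ and $\varepsilon$ is arbitrary, (W) completes the proof. ∎

## 4. A criterion for the structure theorem

Let $\Sigma\subset\overline\Omega$ be a continuum of finite positive length, and put $K=\Sigma\cup(\mathbb R^2\setminus\Omega)$. A *competitor in* $\overline B_r(x)$ is a continuum that agrees with $\Sigma$ outside that ball. Consider the following property.

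**(P)** For each $\varepsilon$ there are $C,c,r_0>0$ such that, for all $x\in\Sigma$, all $r\le r_0$ and all competitors $\Sigma'\subset\overline\Omega$ in $\overline B_r(x)$,

$$\mathcal H^1(\Sigma)-\mathcal H^1(\Sigma')\le Cr\exp\big(-cN_\varepsilon(K,x,r)\big).$$

**Proposition 2.** Property (P) implies the conclusions of Theorem B.

*Proof.* Note that $(\Sigma\setminus B_r)\cup\Gamma$ is a competitor whenever $\Gamma\subset\overline B_r$ is a continuum containing $\Sigma\cap\partial B_r$.

Near points of $\Omega^*$ we may drop the restriction $\Sigma'\subset\overline\Omega$. In the interior this is clear. If $\Omega$ is convex or $C^{1,1}$, the projection onto $\overline\Omega$ is $(1+Cr)$-Lipschitz on $\overline B_r(x)$. Projecting the competitor with $\Gamma=\partial B_r$ gives $\mathcal H^1(\Sigma\cap\overline B_r)\le Cr$. So projecting any competitor shorter than $\Sigma$ adds length at most $Cr^2$. This is absorbed in (P), because $N_\varepsilon\le1+\log_2(1/r)$.

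Let $\omega(y,r)$ be the supremum of $(\mathcal H^1(\Sigma)-\mathcal H^1(\Sigma'))/r$ over competitors in $\overline B_r(y)$.

**Step 1: smallness implies decay.** Suppose a small dyadic $r$ is not $\frac1{10}$-wide at $y\in\Sigma$. Then $\Sigma\cap\partial B_r(y)$ lies in an arc of length $r/5$. Taking this arc as $\Gamma$ gives $\omega(y,r)\ge4/5$. Hence (P) yields fixed $C$ and $a\in(0,\frac12)$ such that, for small $\rho$,

$$\omega(y,r)\le\tfrac12\ \text{ for all }r\le\rho\quad\Longrightarrow\quad\omega(y,r)\le C(r/\rho)^{2a}\ \text{ for all }r\le\rho.\tag{13}$$

**Step 2: decay implies regularity.** Suppose $\omega(y,r)\le Cr^{2a}$ for all $y\in\Sigma$ near $x$ and all small $r$. We show that $x$ is of type 1 or 2. This is the classical argument for almost minimal curves; compare [Mo].

Let $\ell(y,r)=\mathcal H^1(\Sigma\cap B_r(y))$ and $n(y,r)=\#(\Sigma\cap\partial B_r(y))$. Then $n\ge2$ for small $r$, since otherwise $\Sigma\cap B_r$ could be deleted. Also $\partial_r\ell\ge n$ as measures. Comparison with the cone over $\Sigma\cap\partial B_r$ gives $\ell\le rn+Cr^{1+2a}$. So $\ell/r+C'r^{2a}$ is nondecreasing, with a limit $\vartheta(y)\ge2$ as $r\to0$.

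We have $n\ge\vartheta-o(1)$, and the mean of $n$ over $(0,r)$ is at most $\vartheta+o(1)$. Therefore $\vartheta$ is an integer, $n\ge\vartheta$ for small $r$, and every small interval $[r/2,r]$ contains a radius with $n=\vartheta$. A cone with four or more radii has an angle at most $90^\circ$, and can be shortened by $cr$. Hence $\vartheta\in\{2,3\}$.

*Suppose $\vartheta(x)=2$.* By monotonicity, $\ell(y,r)\le2.1\,r$ for all $y$ near $x$ and all small $r$. So $[r/2,r]$ contains a radius $\rho$ with $n(y,\rho)=2$. The two points are joined by an arc of $\Sigma$ inside $\overline B_\rho(y)$, since otherwise $\Sigma\setminus B_\rho(y)$ would be a competitor. Comparison with the chord gives

$$2\rho\le\ell(y,\rho)\le|\text{chord}|+C\rho^{1+2a}.$$

Thus $\Sigma\cap\overline B_\rho(y)$ is within Hausdorff distance $C\rho^{1+a}$ of a diameter. A closed set that is this flat at all nearby points and all small scales is a $C^{1,a}$ curve [DKT, Prop. 9.1].

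*Suppose $\vartheta(x)=3$.* Take a small $\rho$ with $n(x,\rho)=3$. The three points are connected within $\Sigma\cap\overline B_\rho(x)$, since otherwise at most one chord could replace that set.

Every connected set joining the three points has length at least $3\rho-C\rho^{1+2a}$. Moving the vertex of the cone then shows that its angles are $120^\circ+O(\rho^a)$. The set $\Sigma\cap\overline B_\rho(x)$ contains a tripod joining the three points, and has length at most $3\rho+C\rho^{1+2a}$. So it lies within $C\rho^{1+a}$ of the cone.

It follows that $\ell(y,r)\le2.1\,r$ for $y\ne x$ near $x$ and $r\le|y-x|/10$. The previous flatness estimate therefore applies at these points and scales, with a uniform constant. The directions of the cones converge at rate $\rho^a$, by summing over dyadic scales. Hence $x$ is of type 2.

**Step 3: points with infinitely many wide scales.** Suppose that for some $\varepsilon$ the point $x\in\Sigma\cap\Omega^*$ has infinitely many $\varepsilon$-wide scales. This always holds on $\partial\Omega$, by the exterior cone condition. Wideness of a given scale is an open condition on the centre. So (P) gives $\omega(y,r)\le\frac12$ for all $y$ near $x$ and all small $r$. By (13) and Step 2, $x$ is of type 1 or 2.

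**Step 4: the remaining points.** Now suppose that $x\in\Sigma\cap\Omega$ has only finitely many $\varepsilon$-wide scales for every $\varepsilon$. Let $y\in\Sigma$ with $s=|y-x|\to0$. In the annulus $\{s/2<|z-x|<2s\}$, the set $\Sigma$ lies within $o(s)$ of the ray from $x$ through $y$, and it meets every circle about $x$.

So for fixed $\eta$ and small $s$, all dyadic scales in $[\eta s,s/4]$ are $\frac1{10}$-wide at $y$. If $\eta$ is small, (P) and (13) give $\omega(y,r)\le C(r/s)^{2a}$ for $r\le\eta s$. Thus Step 2 applies at $y$.

Fix a much smaller $\eta'$, and compare with a diameter together with two short circular arcs. For small $s$ this gives

$$\ell(y,\eta's)\le2.1\,\eta's,\tag{14}$$

and monotonicity gives $\vartheta(y)=2$.

Hence, in a small punctured disc about $x$, the set $\Sigma$ is a $C^{1,a}$ one-manifold of finite length. Its components are arcs whose ends tend to $x$ or to the outer circle. Those with both ends on the outer circle stay away from $x$, because the total length is finite. Two different ends tending to $x$ would both cross $B_{\eta's}(y)$ near a diameter, contradicting (14). So $x$ is of type 3.

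**Step 5: no loops.** Suppose $\Gamma\subset\Sigma$ is a Jordan curve. The points of Step 4 form a countable set. So almost every $x\in\Gamma$ has infinitely many $\varepsilon$-wide scales for some $\varepsilon$, and also satisfies $\ell(x,r)/r\to2$ by rectifiability. For such $x$ there are arbitrarily small $r$ with $n(x,r)=2$. The two points are joined by $\Gamma\setminus B_r(x)$. Hence $\Sigma\setminus B_r(x)$ is a competitor in $\overline\Omega$ that saves length at least $2r$. This contradicts (P). ∎

## 5. The cost of a local modification

**Lemma 3.** Let $\Sigma_1,\Sigma_2\subset\overline\Omega$ be continua of diameter at least $d_0$. Suppose that they agree outside $\overline B_r(x)$, that both meet this ball, and that $\lambda(\Sigma_1)\le\lambda_0$. Put $N=N_\varepsilon(\Sigma_1\cup\Omega^c,x,r)$. Then for $r\le r_0$,

$$\lambda(\Sigma_1)-\lambda(\Sigma_2)\le Cre^{-cN},$$

where $C,c,r_0$ depend only on $p,\Omega,d_0,\lambda_0,\varepsilon$.

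*Proof.* We may assume $\lambda(\Sigma_2)\le\lambda_0$. Let $u\ge0$ be a normalized first eigenfunction of $\Omega\setminus\Sigma_2$. It is bounded, so $u\le C\tau_{\Omega\setminus\Sigma_2}$. By Theorem A and (W),

$$H:=\sup_{B_{2r}(x)}u\le Cr^\beta e^{-cN}.$$

In $B_{2r}(x)$ replace $u$ by $\min\{u,\,H(|z-x|/r-1)_+\}$. The result belongs to $W^{1,p}_0(\Omega\setminus\Sigma_1)$. The Dirichlet integral increases by at most $4\pi r^{2-p}H^p$, and $\int u^p$ decreases by at most $4\pi r^2H^p$. Since $2-p+p\beta=1$, the lemma follows. ∎

**Proof of Theorem B for (C).** The state function of a competitor $\Sigma'$ satisfies $|u|\le C\tau_{\Omega\setminus\Sigma'}$. Truncate its positive and negative parts as above, with $H=\sup_{B_{2r}}|u|$. This shows that the compliance of $\Sigma'$ exceeds that of $\Sigma$ by at most $C(r^{2-p}H^p+r^2H)$. Minimality gives (P), and Proposition 2 applies. ∎

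## 6. The length constraint

Let $\Sigma$ solve (E), and put $\lambda=\lambda(\Sigma)$. An interior segment strictly raises the eigenvalue of $\Omega$, so $\Sigma\cap\Omega\neq\emptyset$. We must show that any spare length can be converted into a proportional gain in $\lambda$.

**Proposition 4.** Each $x_*\in\Sigma$ has a neighbourhood $O$ with the following property. For small $t>0$ there are diffeomorphisms $\Psi_t$, equal to the identity outside a compact subset of $\Omega$ and converging to the identity in $C^1$ as $t\to0$, such that

$$\lambda(\Psi_t\Sigma)\ge\lambda+ct^2,\qquad \mathcal H^1(\Psi_t\Sigma')\le\mathcal H^1(\Sigma')+C_0t^2 .$$

The second inequality holds for every continuum $\Sigma'$ of length at most $L$ that agrees with $\Sigma$ outside $O$.

**Proof of Theorem B for (E), given Proposition 4.** By compactness it suffices to prove (P) for balls contained in one such $O$. Let $\Sigma'$ be a competitor in $\overline B_r(x)$ that saves length $s>0$. Then $s\le\mathcal H^1(\Sigma\cap\overline B_r(x))$, which tends to $0$ with $r$, uniformly in $x$.

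Take $t^2=s/C_0$. Then $\Psi_t\Sigma'$ is admissible in (E), so

$$cs\le\lambda(\Psi_t\Sigma)-\lambda\le\lambda(\Psi_t\Sigma)-\lambda(\Psi_t\Sigma').$$

Lemma 3, applied in $\overline B_{2r}(\Psi_tx)$, together with (W) gives (P). Proposition 2 concludes the proof. ∎

It remains to prove Proposition 4.

### 6.1. An alternative

By the Faber–Krahn inequality, only finitely many components of $\Omega\setminus\Sigma$ have eigenvalue at most $2\lambda$. Let $D_1,\dots,D_J$ be those with eigenvalue exactly $\lambda$, and let $u_i\ge0$ be their normalized eigenfunctions. The other components stay uniformly above $\lambda$ under $C^1$-small deformations. Put

$$\mathbf S_u=pA(\nabla u)\otimes\nabla u-(|\nabla u|^p-\lambda u^p)\,\mathrm{Id},\qquad\delta_i(X)=-\int\mathbf S_{u_i}:DX .$$

Thus $\delta_i(X)$ is the first variation of $\lambda_p(D_i)$ along the vector field $X$.

Tucker's theorem of the alternative says that for every linear subspace $V\subset\mathbb R^J$ there are nonnegative vectors in $V$ and in $V^\perp$ with complementary supports. Apply it to

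$$V=\{(\delta_i(X))_i:X\in C_c^\infty(\Omega;\mathbb R^2)\}.$$

We obtain an index set $I$, possibly empty, a field $X_0$, and weights $a_i>0$ for $i\in I$, such that

- $\delta_i(X_0)=0$ for $i\in I$, and $\delta_i(X_0)>0$ for $i\notin I$;
- the function $u=\sum_{i\in I}a_i^{1/p}u_i$ satisfies $\operatorname{div}\mathbf S_u=0$ in $\Omega$.

The components with $i\in I$ cannot all be improved at first order. We show that each of them borders a smooth arc, and then improve them at second order.

### 6.2. Stationarity produces smooth arcs

**Lemma 5.** $\nabla u_i\in L^q$ for every $q<\max(p,2)+m$.

*Proof.* Write $u=u_i$. By Theorem A, $u\le Cd^\beta$, and so $|\nabla u|\le Cu/d\le Cu^{-1/m}$. Summing over dyadic levels of $u$, it suffices to prove

$$\int_{\{u<s\}}|\nabla u|^{\max(p,2)}\le Cs .$$

For $p\ge2$, test the equation with $\min(u,s)$.

Let $p<2$. Then $u\in W^{2,p}_{\rm loc}(D_i)$ by [To]. The critical values of a planar $W^{2,1}$ function form a null set [BKK], so almost every level $s$ is regular. Put $\mathsf k=-\operatorname{div}(\nabla u/|\nabla u|)$. Off the critical set the equation reads

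$$-m\Delta u=\lambda u^m|\nabla u|^{2-p}-(2-p)\,\mathsf k\,|\nabla u|,$$

and $\Delta u=0$ almost everywhere on the critical set.

For a regular level, $\int_{\{u=s\}}\mathsf k$ equals $2\pi$ times the number of components of $\{u\ge s\}$ minus the number of its holes. By the minimum principle, each hole contains one of the finitely many components of $\Sigma\cup\Omega^c$. Hence $\int_{\{u=s\}}\mathsf k\ge-C$. The coarea formula now gives

$$\int_{\{u=s\}}|\nabla u|=-\int_{\{u>s\}}\Delta u\le C .$$

Integrating in $s$ finishes the proof. ∎

**Lemma 6.** For each $i\in I$ there is a point $y\in\partial D_i\cap\Omega$, $y\ne x_*$, near which

$$u=|h|,\qquad\Sigma=\{h=0\},\qquad h\in C^2,\qquad\nabla h\ne0,\qquad-\Delta_ph=\lambda|h|^{p-2}h .$$

*Proof.* The matrix field $\mathbf S_u$ is symmetric and divergence free. So locally $\mathbf S_u=\operatorname{cof}D^2w$ for an Airy function $w$. The eigenvalues of $\mathbf S_u$, and hence of $D^2w$, are $\mu_+=m|\nabla u|^p+\lambda u^p$ and $\mu_-=-|\nabla u|^p+\lambda u^p$. Thus

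$$\mu_+(D^2w)+m\,\mu_-(D^2w)=p\lambda u^p\quad\text{a.e.}\tag{15}$$

Equivalently, $f=w_z$ satisfies

$$f_{\bar z}=\frac{p-2}p|f_z|+\frac\lambda2u^p .$$

This is a Beltrami equation $f_{\bar z}=\mathsf bf_z+\frac\lambda2u^p$ with $|\mathsf b|\le k_0:=|p-2|/p$. Since $p(1+k_0)=\max(2,2m)$, Lemma 5 gives $f\in W^{1,r}_{\rm loc}$ for some $r\in(1+k_0,2]$.

Let $\mathcal B$ be the Beurling transform. By [AIS], $\mathrm{Id}-\mathsf b\mathcal B$ is invertible on $L^r$ whenever $1+k_0<r<1+1/k_0$. For a cutoff $\eta$, the function $(\eta f)_{\bar z}\in L^r$ solves an equation $(\mathrm{Id}-\mathsf b\mathcal B)F=F_0$, where $F_0\in L^2$ and $\mathsf b$ have compact support. The $L^2$ solution of this equation has compact support, so it lies in $L^r$ and equals $(\eta f)_{\bar z}$. Hence $w\in W^{2,2}_{\rm loc}$.

In the plane, a $W^{2,2}$ solution of (15) is a viscosity solution [Ln]. The operator in (15) is a Pucci operator, so it is uniformly elliptic and either convex or concave. The right side is Hölder continuous. By the Evans–Krylov–Caffarelli theorem [CC, Thms. 6.6 and 8.1], $D^2w$ is Hölder continuous. So $\mathbf S_u$ is locally Hölder continuous in $\Omega$.

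Since $\Sigma\cap\Omega$ is nonempty and has no isolated points, $\partial D_i\cap\Omega$ is not contained in $\{x_*\}$. So some disc in $D_i$ touches $\Sigma$ at a point $y\in\Omega\setminus\{x_*\}$. By Hopf's lemma, the trace-free part of $\mathbf S_u(y)$ is nonzero. Hence near $y$ there is a nonvanishing Hölder field $\mathsf V$ with $\nabla u=\pm\mathsf V$ off $\Sigma$, the sign being locally constant. In particular $\{u=0\}=\Sigma$ near $y$. Choose axes with $\mathsf V_2\ge c>0$.

On each vertical interval disjoint from $\Sigma$, the function $u$ is strictly monotone. Almost every vertical segment meets $\Sigma$ in finitely many points, and therefore in at most one. On such a segment $u(z)+u(z')\ge c|z-z'|$. By continuity this holds on every vertical segment, so each contains at most one zero.

On the vertical through $y$, the derivative $\partial_2u$ changes sign. It therefore changes sign on nearby verticals too. Thus $\Sigma$ is a continuous graph near $y$.

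Put $h=u$ above the graph and $h=-u$ below it. Then $\nabla h=\mathsf V$, so the graph is $C^1$ and the flux is continuous across it. Hence $h$ solves the stated equation. That equation is nondegenerate near $y$, and Schauder theory gives $h\in C^2$. ∎

### 6.3. Bending an arc

We cut the domain along gradient lines, following an idea of Hersch [He]. Near an arc given by Lemma 6, use as coordinates $h$ and a $C^1$ function that is constant along the gradient lines of $h$. A *tube* $Q$ is a coordinate rectangle $\{|h|<H\}$ of width $\rho$. We take $H$ small and then $\rho/H$ small, as required below.

Choose one tube for each $i\in I$, with disjoint closures that avoid $x_*$. Let $O$ be a neighbourhood of $x_*$ that misses them. Both halves of each tube lie in components with index in $I$.

In each tube, perturb the graph $\gamma_0=\Sigma\cap Q$ by $t\psi_1+s(t)\psi_2$, where $\psi_1,\psi_2$ are smooth and compactly supported. Choose $\psi_1\ne0$ to annihilate the first variations of two functionals: the length, and the integral of $|\nabla h|^p-\lambda|h|^p$ over the upper half of the tube. Choose $\psi_2\ge0$ nonzero. By the implicit function theorem, some $s(t)=O(t^2)$ keeps that integral exactly constant. It is then constant on the lower half as well.

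Call the new arc $\gamma_t$. Let $\Phi_t=\mathrm{id}+O(t)$ be smooth diffeomorphisms, supported in the tubes, that realize these perturbations. They change the length of $\Sigma$ by $O(t^2)$.

**Lemma 7.** $\lambda_p(\Phi_tD_i)\ge\lambda+ct^2$ for $i\in I$ and small $t$.

*Proof.* Let $\phi\ge0$ be the first eigenfunction of $\Phi_tD_i$, with the same $L^p$ norm as $u|_{D_i}$. By simplicity, $\phi\to u$ locally uniformly in $D_i$ as $t\to0$. Since $\gamma_t\to\gamma_0$ in $C^2$, barriers give $|\nabla\phi|\le C$ in the tubes for small $t$, with $C$ independent of $H$ and $\rho$.

Let $U$ be a deformed half-tube contained in $\Phi_tD_i$. Changing the sign of $h$ if necessary, its far end is $\Gamma=\{h=H\}$. Put

$$\mathcal J_U(\phi)=\int_U(|\nabla\phi|^p-\lambda\phi^p)-H^{-m}\int_\Gamma|\nabla h|^m\phi^p .$$

Outside the tubes, integrate Picone's inequality

$$|\nabla\phi|^p\ge A(\nabla u)\cdot\nabla\frac{\phi^p}{(u+\epsilon)^m}$$

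and let $\epsilon\to0$. The lateral sides of the tubes carry no flux, so

$$\big(\lambda_p(\Phi_tD_i)-\lambda\big)\int\phi^p\ge\sum_U\mathcal J_U(\phi).$$

It suffices to prove $\mathcal J_U(\phi)\ge ct^2$ for each $U$. By homogeneity, we may multiply $\phi$ by a factor tending to $1$ so that $W=\phi-h$ has mean zero on $\Gamma$.

For vectors or scalars put $B(\xi,\xi_0)=|\xi|^p-pA(\xi_0)\cdot\xi+m|\xi_0|^p$. The equation for $h$ and the choice of $s(t)$ give

$$\int_U\big(A(\nabla h)\cdot\nabla\phi-\lambda|h|^{p-2}h\phi\big)=\int_\Gamma|\nabla h|^m\phi,$$

$$\int_U\big(|\nabla h|^p-\lambda|h|^p\big)=H\int_\Gamma|\nabla h|^m .$$

Therefore

$$\mathcal J_U(\phi)=\int_UB(\nabla\phi,\nabla h)-\lambda\int_UB(\phi,h)-H^{-m}\int_\Gamma|\nabla h|^mB(\phi,H).\tag{16}$$

Put $\mathcal D=\int_U|\nabla W|^2$ and $q=\min(p,2)$. We estimate the three terms of (16), with constants independent of $H$ and $\rho$.

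- The first is at least $c\mathcal D$, because $|\nabla h|\asymp1$ and $|\nabla\phi|\le C$.
- The trace Poincaré inequality in the square at the end of the tube gives $\int_\Gamma W^2\le C\rho\mathcal D$. For small $t$ we have $B(\phi,H)\le CH^{p-2}W^2$ on $\Gamma$. So the third term has size at most $C(\rho/H)\mathcal D$.
- We have $B(\phi,h)\le C|h|^{q-2}W^2$. Integrating along gradient lines from $\Gamma$, the second term has size at most $CH^{q-1}\big(\int_\Gamma W^2+H\mathcal D\big)\le CH^q\mathcal D$.

With $H$ and $\rho/H$ fixed small, we get $\mathcal J_U(\phi)\ge c\mathcal D$. Finally, $W=-h$ on $\gamma_t$, so

$$ct^2\le\int_{\gamma_t}W^2\le C\mathcal D.\qquad∎$$

**Proof of Proposition 4.** Put $\Psi_t=(\mathrm{id}+t^2X_0)\circ\Phi_t$, with $\Phi_t=\mathrm{id}$ if $I=\emptyset$. The length estimate holds by construction.

By simplicity, the normalized first eigenfunction of $\Psi_tD_i$ converges to $u_i$ in $W^{1,p}$. Pull it back by $\mathrm{id}+t^2X_0$ and use it as a test function on $\Phi_tD_i$. This gives

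$$\lambda_p(\Psi_tD_i)\ge\lambda_p(\Phi_tD_i)+t^2\big(\delta_i(X_0)+o(1)\big).$$

If $i\notin I$, then $\Phi_tD_i=D_i$ and $\delta_i(X_0)>0$. If $i\in I$, then $\delta_i(X_0)=0$ and Lemma 7 applies. In both cases $\lambda_p(\Psi_tD_i)\ge\lambda+ct^2$. This proves Proposition 4 and completes the proof of Theorem B. ∎
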